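\documentclass[10pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\rhe}{\rho_\eps}
\newcommand{\ue}{u_\eps}
\newcommand{\me}{m_\eps}
\newcommand{\io}{\int_\Om}
\newcommand{\iT}{\int_{\Om_T}}
\newcommand{\norm}[2][]{\|#2\|_{#1}}
\newcommand{\Lom}[1]{L^{#1}(\Om)}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hPhi}{\widehat{\Phi}}
\newcommand{\bk}{\overline{b_k}}
\newcommand{\hk}{\overline{h_k}}
\newcommand{\pbar}{\overline{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

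\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}{Remark}[section]

\title{Global weak solutions for adiabatic exponents $\gamma>\frac76$ in the compressible Navier--Stokes system in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
\noindent
We consider the isentropic Navier--Stokes system
\[
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+a\nabla\rho^\gamma=\mu\Delta u+(\lambda+\mu)\nabla\dv u
\end{cases}
\]
in bounded three-dimensional domains (with no-slip boundary conditions and constant viscosities). We prove that arbitrary initial data of finite energy admit a global weak solution whenever $\gamma>\frac76$. This lowers the threshold $\frac32$ of the Lions--Feireisl theory and includes the case of air, $\gamma=\frac75$. The main step is an interior bound for the density in $L^{\gamma+\frac13}$, which holds for every $\gamma>1$.\\
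\textbf{Math Subject Classification (MSC2020):} 35Q30, 76N10, 35D30, 35B45, 35J96
\end{abstract}

\section{Introduction}

The isentropic motion of a viscous gas with density $\rho$ and velocity $u$ in a bounded domain $\Om\subset\R^3$ is described by
\begin{subequations}\label{sys}
\begin{align}
&\rho_t+\dv(\rho u)=0&&\text{in }(0,\infty)\times\Om,\label{sys:rho}\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\dv S&&\text{in }(0,\infty)\times\Om,\label{sys:m}\\
&u=0&&\text{on }(0,\infty)\times\partial\Om,\\
&\rho(0,\cdot)=\rho_0,\quad(\rho u)(0,\cdot)=m_0&&\text{in }\Om,
\end{align}
\end{subequations}
where pressure and viscous stress are given by
\begin{equation}\label{const}
p=a\rho^\gamma,\qquad S=\mu\nabla u+(\lambda+\mu)(\dv u)I,
\end{equation}
with $a>0$, $\gamma>1$, $\mu>0$ and $\lambda+\frac23\mu\ge0$. For large data, the basic information on this system is the energy inequality. Whether global solutions can be built on it depends on $\gamma$, and the existence theory requires $\gamma>\frac32$. Here we ask whether smaller exponents are admissible, and we show that all $\gamma>\frac76$ are (Theorem~\ref{thm:main}).\\

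The value of this threshold matters for applications. An ideal gas whose molecules have $n$ degrees of freedom has $\gamma=1+\frac2n$. The condition $\gamma>\frac32$ thus allows monatomic gases only. It excludes diatomic gases such as air ($\gamma=\frac75$) and all polyatomic ones (for instance $\gamma=\frac43$). The condition $\gamma>\frac76$ allows every $n\le11$.\\

Global weak solutions for large data were first constructed by Lions \cite{lions2}, for $\gamma\ge\frac95$. Feireisl \cite{feireisl01} found a way to dispense with square integrability of the density, and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} thereby reached $\gamma>\frac32$. The theory has since been extended to more general pressure laws and stress tensors (see \cite{feireisl02,bresch_jabin} and the books \cite{feireisl_book,NS}), but these extensions do not lower the required growth of the pressure.

The obstruction lies in the convective term. The energy controls $\rho$ in $\Lom\gamma$ and $u$ in $\Lom6$, which does not prevent $\rho|u|^2$ from concentrating if $\gamma\le\frac32$. The usual pressure estimate gives $\rho\in L^{\frac53\gamma-1}$, and it ceases to be an improvement at the same value of $\gamma$. For $\gamma=\frac32$, Plotnikov \cite{plotnikov} excluded concentration of the kinetic energy by a logarithmic gain of integrability. For smaller $\gamma$, Hu \cite{hu19,hu21} has confined possible concentrations to small exceptional sets.

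Exponents close to $1$ can be treated under symmetry assumptions \cite{JZ1,JZ2}, for small data \cite{hoff}, in two dimensions \cite{PW2d}, for steady flows \cite{PWsteady}, or if the viscosity degenerates with the density in a particular way \cite{vasseur_yu}. For \eqref{sys}, \eqref{const} with general data, existence has to our knowledge remained open for every $\gamma<\frac32$.\\

For inviscid gases, better integrability of the density is known. Serre \cite{serre} observed that the Euler equations say that a positive semidefinite tensor is divergence-free in space-time. By means of the Monge--Amp\`ere equation he deduced a bound for $\iint\rho^{1/3}p$. Viscous stresses destroy the positivity on which this argument rests. We will show that the estimate nevertheless survives.\\

We assume that the initial data satisfy
\begin{equation}\label{init}
0\le\rho_0\in\Lom\gamma,\qquad m_0=0\text{ a.e. on }\{\rho_0=0\},\qquad\frac{|m_0|^2}{\rho_0}\in\Lom1,
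\end{equation}
and use the customary solution concept. Given a pressure law $p=p(\rho)$, let $P(s):=s\int_0^sp(\tau)\tau^{-2}\,d\tau$. For $T\in(0,\infty]$, a \emph{finite energy weak solution} on $(0,T)$ is a pair
\[
0\le\rho\in C_w([0,T);\Lom\gamma),\qquad u\in L^2((0,T);W_0^{1,2}(\Om))
\]
with the following properties. The momentum $\rho u$ has a representative $m\in C_w([0,T);\Lom{\frac{2\gamma}{\gamma+1}})$, and $\rho(0)=\rho_0$, $m(0)=m_0$. Equation \eqref{sys:m} holds in $\cD'((0,T)\times\Om)$. After extension of $\rho$ and $u$ by zero, \eqref{sys:rho} and
\begin{equation}\label{renorm}
\beta(\rho)_t+\dv(\beta(\rho)u)+\big(\rho\beta'(\rho)-\beta(\rho)\big)\dv u=0
\end{equation}
hold in $\cD'((0,T)\times\R^3)$ for every $\beta\in C^1([0,\infty))$ whose derivative has compact support. Finally, for a.e.\ $t\in(0,T)$,
\begin{equation}\label{energy}
\io\Big(\frac12\rho|u|^2+P(\rho)\Big)(t)+\int_0^t\io\Big(\mu|\nabla u|^2+(\lambda+\mu)(\dv u)^2\Big)\le\io\Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big).
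\end{equation}

As larger exponents are covered by \cite{FNP}, we state the result for $\gamma\le\frac32$.

\begin{theorem}\label{thm:main}
Let $\Om\subset\R^3$ be a bounded smooth domain, and let $a>0$, $\mu>0$, $\lambda+\frac23\mu\ge0$ and $\gamma\in(\frac76,\frac32]$. For all $\rho_0,m_0$ fulfilling \eqref{init}, the problem \eqref{sys}, \eqref{const} has a finite energy weak solution on $(0,\infty)$, and
\[
\rho\in C([0,\infty);\Lom1)\cap L^{\gamma+\frac13}_{loc}((0,\infty)\times\Om).
\]
\end{theorem}

The estimate behind this theorem uses nothing about $S$ except its square integrability.

\begin{theorem}\label{thm:est}
Let $\gamma>1$, $a>0$ and $L>0$, let $O\subset\R\times\R^3$ be open and $K\subset O$ compact. Then there is $C>0$ with the following property. If measurable functions $\rho,p\colon O\to[0,\infty)$, $u\colon O\to\R^3$ and $S\colon O\to\R^{3\times3}$ satisfy
\[
p\ge a\rho^\gamma,\qquad\int_O\big(\rho+\rho|u|^2+p+|S|^2\big)\le L,
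\]
and solve \eqref{sys:rho} and \eqref{sys:m} in $\cD'(O)$, then
\[
\int_K\rho^{\frac13}p\le C.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:est} applies to every finite energy weak solution. In the interior it improves on the exponent $\frac53\gamma-1$ for all $\gamma<2$; for monatomic gases, $\gamma=\frac53$, it gives $\rho\in L^2_{loc}$. The condition $\gamma>\frac76$ in Theorem~\ref{thm:main} is the condition $\gamma+\frac13>\frac32$. We do not claim that it is optimal, and existence for $\gamma\le\frac76$ is not settled here.
\end{remark}

The solution will be the limit of solutions with a stiffer pressure, to which the known theory applies. For $\eps\in(0,1)$ we let
\begin{subequations}\label{approx}
\begin{align}
&p_\eps(s):=as^\gamma+\eps s^5,\qquad s\ge0,\label{approx:p}\\
&\rho_{0\eps}:=\min\{\rho_0,\eps^{-\frac1{10}}\},\qquad m_{0\eps}:=\frac{\rho_{0\eps}}{\rho_0}m_0\one_{\{\rho_0>0\}}.\label{approx:init}
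\end{align}
\end{subequations}

The main task is to prevent concentration as $\eps\to0$, and our way of doing this has an analogue in chemotaxis. In \cite{lankeit}, Lankeit obtains equiintegrability for a Keller--Segel system in two steps. First he chooses a convex function $\Phi$ tailored to a given $L^1$ datum. Since $\Phi''$ also enters a term without a sign, he then imposes a cap on $\Phi''$ and keeps the new second derivative at this cap until it has made up for what was cut off. The growth for which $\Phi$ was chosen is thereby preserved.

We carry out two similar steps for convex functions of $(t,x)$. The tailored function is provided by the Monge--Amp\`ere equation, as in \cite{serre} (see also \cite{GRS} for further uses of nonlinear elliptic equations against concentration). The term without a sign is the viscous one, and the cap is imposed on the spatial Hessian. The new point is that where the cap is attained, the pressure, and hence the density, is under better control. This pays for additional convexity in time, with which the effect of the cap can be repaired on a much smaller set. Iterating over a sequence of caps proves Theorem~\ref{thm:est}; this is the content of Section~\ref{sec:high}.

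Sections~\ref{sec:limit} and~\ref{sec:proof} follow the compactness method of \cite{lions2,feireisl01,FNP}. We give the details, because some bounds that are uniform in time in those works are available here only locally and after integration in time.\\

\textbf{Notation.}
Points of $\R^4$ are written as $z=(t,x)$, $B_R\subset\R^4$ is the open ball of radius $R$ around $0$, and $\Om_T:=(0,T)\times\Om$. The operators $\nabla$, $\dv$, $\Delta$ and $D_x^2$ act on $x$, whereas $D^2$ is the Hessian in $z$. We put $E:=\operatorname{diag}(1,0,0,0)$ and $\Pi:=\operatorname{diag}(0,1,1,1)$. Inequalities between symmetric matrices are those of quadratic forms, and $|M|^2=M:M$. The domain, the parameters and the data are as in Theorem~\ref{thm:main}, except in Subsections~\ref{sec:MA}--\ref{sec:est}, which concern Theorem~\ref{thm:est}. Statements about $\Om_T$ refer to $\eps<\frac1T$. Constants $C_i$ keep their meaning throughout, and the numbering of constants $c_i$ starts anew in each proof.

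\section{Approximate solutions and basic estimates}

\begin{lemma}\label{lem:ex}
For every $\eps\in(0,1)$, the problem \eqref{sys} with $S$ as in \eqref{const}, pressure \eqref{approx:p} and data \eqref{approx:init} has a finite energy weak solution $(\rhe,\ue)$ on $(0,\frac1\eps)$.
\end{lemma}
\begin{proof}
We use the known existence theorem for general pressure laws (\cite[Thm.~1.1]{feireisl02}; see also \cite[Ch.~7]{feireisl_book} and \cite[Ch.~7]{NS}, in particular for the integrated form \eqref{energy} of the energy inequality). It provides such a solution on any finite time interval if $p\in C^1([0,\infty))$ satisfies $p(0)=0$ and $\frac1cs^{\Gamma-1}-c\le p'(s)\le cs^{\Gamma-1}+c$ for some $c>0$ and $\Gamma>\frac32$, and if the data fulfil \eqref{init} with $\Gamma$ in place of $\gamma$. Here these conditions hold with $\Gamma=5$.
\end{proof}

We fix these solutions and denote their momenta by $\me$.

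\begin{lemma}\label{lem:energy}
There is $C_1>0$ such that for every $\eps\in(0,1)$ and a.e.\ $t\in(0,\frac1\eps)$,
\[
\io\big(\rhe+\rhe^\gamma+\rhe|\ue|^2+p_\eps(\rhe)\big)(t)+\norm[\Lom{\frac{2\gamma}{\gamma+1}}]{\me(t)}\le C_1,\qquad\int_0^{1/\eps}\norm[W^{1,2}(\Om)]{\ue}^2\le C_1.
\]
\end{lemma}
\begin{proof}
The potential belonging to $p_\eps$ is $P_\eps(s)=\frac a{\gamma-1}s^\gamma+\frac\eps4s^5\ge\frac14p_\eps(s)$. By \eqref{approx:init},
\begin{equation}\label{initenergy}
\io\Big(\frac{|m_{0\eps}|^2}{2\rho_{0\eps}}+P_\eps(\rho_{0\eps})\Big)\le\io\Big(\frac{|m_0|^2}{2\rho_0}+\frac a{\gamma-1}\rho_0^\gamma\Big)+\sqrt\eps\,|\Om|.
\end{equation}
The claim now follows from \eqref{energy}, Poincar\'e's inequality and H\"older's inequality, applied to $\me=\sqrt{\rhe}\cdot\sqrt{\rhe}\ue$.
\end{proof}

We also need two standard facts about the continuity equation, which go back to DiPerna and Lions \cite{DL}.

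\begin{lemma}\label{lem:DL}
Let $T>0$, and let $u\in L^2((0,T);W_0^{1,2}(\Om))$, $b\in L^\infty(\Om_T)$ and $h\in L^1(\Om_T)$, extended by zero, satisfy $b_t+\dv(bu)+h=0$ in $\cD'((0,T)\times\R^3)$. Then $b$ has a representative in $C([0,T];\Lom1)$, and for every $\beta\in C^1(\R)$,
\[
\beta(b)_t+\dv(\beta(b)u)+\big(b\beta'(b)-\beta(b)\big)\dv u+\beta'(b)h=0\qquad\text{in }\cD'((0,T)\times\R^3).
\]
\end{lemma}
\begin{proof}
Let $(\cdot)^\delta$ denote mollification in $x$. The commutator lemma \cite[Lemma~II.1]{DL} states that $\dv(b^\delta u)-(\dv(bu))^\delta\to0$ in $L^1$ as $\delta\to0$. Hence $b^\delta_t+\dv(b^\delta u)+h_\delta=0$ with $h_\delta\to h$ in $L^1$. Multiplying by $\beta'(b^\delta)$ and letting $\delta\to0$ gives the identity. Multiplying the equation for $d:=b^\delta-b^{\delta'}$ by $\operatorname{sgn}d$ gives
\[
\sup_{t\in[0,T]}\norm[L^1(\R^3)]{d(t)}\le\frac1T\norm[L^1((0,T)\times\R^3)]{d}+\norm[L^1((0,T)\times\R^3)]{h_\delta-h_{\delta'}},
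\]
so that $b^\delta$ converges in $C([0,T];L^1(\R^3))$.
\end{proof}

We fix a smooth concave function $b_1\colon[0,\infty)\to[0,2]$ with $b_1(s)=s$ for $s\le1$ and $b_1(s)=2$ for $s\ge3$. For $k\in\N$ we set
\[
b_k(s):=kb_1\Big(\frac sk\Big),\qquad L_k(s):=s\int_1^s\frac{b_k(\tau)}{\tau^2}\,d\tau,\qquad L_k(0):=0.
\]
Then $0\le b_k'\le1$ and
\begin{equation}\label{bk}
0\le s-b_k(s)\le s\one_{\{s\ge k\}}\le k^{1-\gamma}s^\gamma,\qquad0\le b_k(s)-sb_k'(s)\le b_k(s)\one_{\{s\ge k\}}.
\end{equation}
The function $L_k$ is convex and uniformly continuous, it is affine on $[3k,\infty)$, and $sL_k'(s)-L_k(s)=b_k(s)$.

\begin{lemma}\label{lem:Lk}
Let $T>0$, $u\in L^2((0,T);W_0^{1,2}(\Om))$ and $0\le\rho\in C_w([0,T];\Lom\gamma)$ with $\rho u\in L^1(\Om_T)$. Suppose that \eqref{sys:rho} and \eqref{renorm} hold in $\cD'((0,T)\times\R^3)$. Then $\rho\in C([0,T];\Lom1)$ and
\begin{equation}\label{Lk}
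\io L_k(\rho(T))-\io L_k(\rho(0))=-\iT b_k(\rho)\dv u\qquad\text{for all }k\in\N.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{renorm} and Lemma~\ref{lem:DL}, $b_k(\rho)$ has a representative in $C([0,T];\Lom1)$. By \eqref{bk}, $b_k(\rho)\to\rho$ in $L^\infty((0,T);\Lom1)$. So $\rho$ has such a representative too, and it agrees with the weakly continuous one.

For $\delta>0$, the function $\beta(s):=L_k(s+\delta)$ is the sum of a linear function and one admissible in \eqref{renorm}, so \eqref{renorm} holds for it. We integrate this equation over space and time. Since $s\beta'(s)-\beta(s)=b_k(s+\delta)-\delta L_k'(s+\delta)\to b_k(s)$ and $\beta\to L_k$ uniformly as $\delta\to0$, we obtain \eqref{Lk}.
\end{proof}

\section{Higher integrability}\label{sec:high}

In the setting of Theorem~\ref{thm:est}, consider the matrix field
\begin{equation}\label{def:A}
A:=\rho\,(1,u)\otimes(1,u)+p\,\Pi,\qquad\text{for which}\qquad A\ge p\,\Pi\ge0,\quad A:E=\rho,\quad\det A=\rho p^3.
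\end{equation}
Testing \eqref{sys:rho} by $\varphi_t$ and \eqref{sys:m} by $\nabla\varphi$ and adding the results, we find
\begin{equation}\label{divdiv}
\int_OA:D^2\varphi=\int_OS:D_x^2\varphi\qquad\text{for all }\varphi\in C_c^\infty(O).
\end{equation}
Given a nonnegative function $f$ of which we only control the integral, we would like to have a function $\Phi$ with the following properties:
\begin{itemize}
\item convexity, so that the convective part of $A:D^2\Phi$ has a sign and need not be estimated;
\item $\det D^2\Phi\ge f$, so that $A:D^2\Phi\ge4(f\det A)^{1/4}$;
\item agreement with a fixed quadratic polynomial outside a ball, so that their difference can serve as $\varphi$ in \eqref{divdiv};
\item a bound for $D_x^2\Phi$ in $L^2$, to control the viscous term.
\end{itemize}
Subsection~\ref{sec:MA} supplies the first three. In Subsection~\ref{sec:cap} we obtain the fourth, at the price of a loss of convexity in the time direction on a sequence of small sets. In Subsection~\ref{sec:est} the pressure compensates for this loss.

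\subsection{The Monge--Amp\`ere equation: A first choice of \texorpdfstring{$\Phi$}{Phi}}\label{sec:MA}

For a convex function $\Phi$, let $\MA\Phi(F):=|\partial\Phi(F)|$ denote its Monge--Amp\`ere measure. We use the following classical facts.
\begin{itemize}
\item[(M1)] At almost every point, $\Phi$ has a Taylor expansion of second order, whose matrix we denote by $D^2\Phi$. The distributional Hessian of $\Phi$ is a positive semidefinite measure whose absolutely continuous part has density $D^2\Phi$. The absolutely continuous part of $\MA\Phi$ has density $\det D^2\Phi$ (\cite[Ch.~6]{EG}, \cite[Sec.~4]{mccann}).
\item[(M2)] If convex functions $\Phi_n$ converge locally uniformly to $\Phi$, then $\MA\Phi_n\to\MA\Phi$ weakly as measures (\cite[Sec.~1.2]{gutierrez}).
\item[(M3)] For every ball $B$, $0\le f\in L^1(B)$ and $g\in C(\partial B)$ there is a convex $w\in C(\overline B)$ with $\MA w=f\,dz$ in $B$ and $w=g$ on $\partial B$. Every convex $\Phi\in C(\overline B)$ with $\MA\Phi\ge f\,dz$ in $B$ and $\Phi\le g$ on $\partial B$ satisfies $\Phi\le w$ (\cite[Thms.~1.6.2 and 1.4.6]{gutierrez}).
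\end{itemize}
By (M1), the inequality $\MA\Phi\ge f\,dz$ is equivalent to $\det D^2\Phi\ge f$ a.e. We use the pointwise Hessian $D^2$ also for semiconvex functions, that is, for functions which become convex upon addition of a quadratic polynomial. If two such functions agree on a measurable set, then their Hessians agree a.e.\ on this set, as one sees by comparing the expansions at points of density.

In this subsection and the next, $f$ denotes a function with
\begin{equation}\label{f}
0\le f\in L^\infty(\R^4),\qquad f=0\text{ outside }B_1,\qquad\int_{\R^4}f\le1,
\end{equation}
and $Q_0(z):=3(|z|^2-3)$.

\begin{lemma}\label{lem:Phi0}
There is a convex function $\Phi_0\colon\R^4\to\R$ such that
\[
\det D^2\Phi_0\ge f\text{ a.e.}\qquad\text{and}\qquad Q_0\le\Phi_0\le Q_0+9\cdot\one_{B_2}.
\]
\end{lemma}
\begin{proof}
Let $w$ be given by (M3) for $B=B_2$ and $g=0$, so that $w\le0$, and let $d:=-\min w$. If $|\xi|<\frac d4$, then $w(z)-\xi\cdot z$ attains its minimum over $\overline{B_2}$ in the interior. Hence $B_{d/4}\subset\partial w(B_2)$, and \eqref{f} yields $d\le4$. Consequently $Q_0\le-6<w$ in $B_1$, while $Q_0>0\ge w$ for $\sqrt3<|z|\le2$. It remains to put $\Phi_0:=\max\{w,Q_0\}$ in $B_2$ and $\Phi_0:=Q_0$ elsewhere.
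\end{proof}

\subsection{Capping the second derivatives of \texorpdfstring{$\Phi$}{Phi}}\label{sec:cap}

For $s>0$, let $\mathcal C_s$ be the class of functions $w\colon\R^4\to\R$ for which $x\mapsto w(t,x)-\frac s2|x|^2$ is concave for every $t$. The next lemma is our counterpart of \cite[Lemma~3.3]{lankeit}: The modified function obeys the cap, and it attains the cap wherever it differs from the original one. The formula in the proof is of Lasry--Lions type \cite{lasry_lions}.

\begin{lemma}\label{lem:cap}
Let $s>0$, and let $\Phi\colon\R^4\to\R$ be convex and agree outside a bounded set with a quadratic polynomial $Q$ such that $D_x^2Q<sI$. Then there is a smallest function $\hPhi\in\mathcal C_s$ with $\hPhi\ge\Phi$. It is convex, its distributional spatial Hessian is a function with $0\le D_x^2\hPhi\le sI$, and
\begin{equation}\label{attained}
s\text{ is an eigenvalue of }D_x^2\hPhi\quad\text{a.e. in }\{\hPhi>\Phi\}.
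\end{equation}
\end{lemma}
\begin{proof}
We define
\[
H(t,y):=\sup_{\xi\in\R^3}\Big(\Phi(t,y+\xi)-\frac s2|\xi|^2\Big),\qquad\hPhi(t,x):=\inf_{y\in\R^3}\Big(H(t,y)+\frac s2|x-y|^2\Big).
\]
The function $H$ is finite because $D_x^2Q<sI$, and it is convex as a supremum of convex functions. Thus $\hPhi\ge\Phi$ arises by minimizing a convex function of $(t,x,y)$ over $y$, and is therefore convex.

Fix $t$ and let $g(x):=\frac s2|x|^2-\Phi(t,x)$. Since $H(t,y)$ is the least number $c$ with $c+\frac s2|\cdot-y|^2\ge\Phi(t,\cdot)$, the function $\check g(x):=\frac s2|x|^2-\hPhi(t,x)$ is the supremum of all affine minorants of $g$, that is, its convex envelope. This shows that $\hPhi$ is the smallest majorant of $\Phi$ in $\mathcal C_s$. Together with convexity, it also gives the bounds on the spatial Hessian.

As $g$ is continuous and grows superlinearly, Carath\'eodory's theorem lets us write every $x$ as a finite convex combination $x=\sum_i\tau_ix_i$ with $\tau_i>0$ and $\check g(x)=\sum_i\tau_ig(x_i)$. Then $\check g$ is affine on the convex hull of the points $x_i$. If $\check g(x)<g(x)$, these points do not all coincide, so $\check g$ is affine on a segment with $x$ in its interior. If $e$ is the unit direction of this segment and $\hPhi$ has a second-order expansion at $(t,x)$, then $e\cdot D_x^2\hPhi(t,x)e=s$. In view of $D_x^2\hPhi\le sI$, this proves \eqref{attained}.
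\end{proof}

Capping may destroy the lower bound for the determinant. We restore it by solving an obstacle problem (cf.\ \cite{lee} for such problems) and estimate the set on which a change is needed.

\begin{lemma}\label{lem:repair}
Let $U\le V$ be convex functions on $\R^4$ which agree outside $B_3$, and let $\det D^2U\ge f$ a.e. Then there is a convex function $\Phi$ such that
\[
U\le\Phi\le V,\qquad\det D^2\Phi\ge f\text{ a.e.},\qquad\int_{\{\Phi<V\}}\det D^2V\le1.
\]
\end{lemma}
\begin{proof}
The set $X$ of convex functions $\Phi$ with $U\le\Phi\le V$ and $\MA\Phi\ge f\,dz$ contains $U$. It is compact with respect to uniform convergence, by the Arzel\`a--Ascoli theorem and (M2). We let $\Phi$ maximize $\int_{B_3}\Phi$ over $X$ and consider the open set $N:=\{\Phi<V\}\subset B_3$.

Each point of $N$ is the centre of a ball $B$ with $\max_{\overline B}\Phi<\min_{\overline B}V$. Let $w$ be the function from (M3) with boundary values $\Phi$. Then $\Phi\le w\le\max_{\partial B}\Phi<V$ in $B$. We extend $w$ by $\Phi$ outside $B$. The extension is continuous and has a local supporting hyperplane at every point, since at points outside $B$ a supporting hyperplane of $\Phi$ will do. It is therefore convex: Otherwise it would exceed one of its chords, and there could be no local support at the first point of the segment where the excess is maximal. As also $\det D^2w\ge f$ a.e., we have $w\in X$, and maximality forces $w=\Phi$. We conclude that $\MA\Phi=f\,dz$ in $N$.

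If $\ell$ is an affine function supporting $V$ at a point of $N$, then $\Phi-\ell$ is negative at this point and nonnegative outside $N$. So $\Phi-\ell$ attains its global minimum in $N$. This means that $\partial V(N)\subset\partial\Phi(N)$, and (M1) and \eqref{f} give
\[
\int_N\det D^2V\le\MA V(N)\le\MA\Phi(N)=\int_Nf\le1.\qedhere
\]
\end{proof}

We now apply these two lemmata alternately. (Contact sets for a geometric sequence of openings are familiar from $W^{2,p}$ estimates for elliptic equations, cf.\ \cite[Ch.~7]{CC}; here the function itself changes in each step.)

\begin{lemma}\label{lem:test}
For every $\alpha\in(0,1)$ there is $C_2=C_2(\alpha)>0$ with the following property. For each $f$ as in \eqref{f} there are open sets $B_3\supset G_0\supset G_1\supset\dots$, semiconvex functions $\varphi_j\colon\R^4\to\R$ vanishing outside $B_3$, and measurable symmetric matrix fields $M_j$ such that for all $j\ge0$ the distributional spatial Hessian of $\varphi_j$ is a bounded function and
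\begin{align}
&|G_j|\le C_2\,2^{-2(1+\alpha)j},\label{t:G}\\
&\norm[L^2(\R^4)]{D_x^2\varphi_j}\le C_2,\label{t:L2}\\
&0\le M_j\le D^2\varphi_j+C_2I+\sum_{i<j}2^{(1+4\alpha)i}\one_{G_i}E\qquad\text{a.e.},\label{t:M}\\
&\Pi:M_j\ge2^j\quad\text{a.e. in }G_j,\qquad\det M_j\ge f\quad\text{a.e. outside }G_j.\label{t:gain}
\end{align}
\end{lemma}
\begin{proof}
We fix $0\le\eta\in C_c^\infty(B_3)$ with $\eta=9$ in $B_2$, let $s_0:=7+\norm[L^\infty]{D^2\eta}$, and set
\[
s_j:=2^js_0,\qquad\delta_j:=2^{-\alpha j},\qquad\kappa_j:=2^{(1+4\alpha)j},\qquad R_j(t,x):=\frac{\kappa_j}2t^2+\frac{\delta_j}2|x|^2,
\]
as well as $Q_{j+1}:=Q_j+R_j$. Note that $0\le D_x^2Q_j\le(6+j)I<s_jI$.

\emph{Construction.} We define convex functions $\Phi_j$ with $\det D^2\Phi_j\ge f$ a.e.\ and let $\hPhi_j$ be the function which Lemma~\ref{lem:cap} yields for $\Phi_j$ and $s=s_j$. Both will agree with $Q_j$ outside $B_3$. We put $G_j:=\{\hPhi_j>\Phi_j\}$.

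For $j=0$ we take $\Phi_0$ from Lemma~\ref{lem:Phi0}. As $Q_0+\eta\in\mathcal C_{s_0}$, we have $Q_0\le\Phi_0\le\hPhi_0\le Q_0+\eta$. Given $\Phi_j$, we obtain $\Phi_{j+1}$ from Lemma~\ref{lem:repair} with $U=\Phi_j+R_j$ and $V=V_j:=\hPhi_j+R_j$. Because $s_j+\delta_j\le s_{j+1}$, we have $V_j\in\mathcal C_{s_{j+1}}$, so the minimality of $\hPhi_{j+1}$ shows that
\begin{equation}\label{chain}
\Phi_j+R_j\le\Phi_{j+1}\le\hPhi_{j+1}\le\hPhi_j+R_j.
\end{equation}
In particular, $\Phi_{j+1}=\hPhi_{j+1}=Q_{j+1}$ outside $B_3$, and $G_{j+1}\subset\{\Phi_{j+1}<V_j\}\subset G_j$.

\emph{Size of $G_j$.} If $M\ge0$ has the spatial block $M'$, then $\det(M+\kappa E)=\det M+\kappa\det M'\ge\kappa\det M'$. We apply this to $M=D^2\hPhi_j+\delta_j\Pi$ and use \eqref{attained} to find
\[
\det D^2V_j\ge\kappa_j\det\big(D_x^2\hPhi_j+\delta_jI\big)\ge\kappa_js_j\delta_j^2\ge2^{2(1+\alpha)j}\qquad\text{a.e. in }G_j.
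\]
The integral estimate in Lemma~\ref{lem:repair} thus gives $|G_{j+1}|\le2^{-2(1+\alpha)j}$. Together with $G_0\subset B_3$, this proves \eqref{t:G}.

\emph{The functions $\varphi_j$.} We let $\varphi_j:=\hPhi_j-Q_j$. Then $-s_jI\le D_x^2\varphi_j\le s_jI$, so that $|D_x^2\varphi_j|\le2s_j$. Outside $G_j$ all functions in \eqref{chain} coincide, and hence $\varphi_{j+1}=\varphi_j$ there. Therefore
\[
\norm[L^2]{D_x^2\varphi_j}\le\norm[L^2]{D_x^2\varphi_0}+\sum_{i<j}\norm[L^2(G_i)]{D_x^2\varphi_{i+1}-D_x^2\varphi_i}\le2s_0|B_3|^{\frac12}+\sum_{i=0}^\infty4s_{i+1}|G_i|^{\frac12}.
\]
By \eqref{t:G}, the terms of this series are bounded by a multiple of $2^{-\alpha i}$. This proves \eqref{t:L2}.

\emph{The matrices $M_j$.} We define
\[
M_j:=D^2\varphi_j+6I+\sum_{i<j}\delta_i\Pi+\sum_{i<j}\kappa_i\one_{G_i}E.
\]
The upper bound in \eqref{t:M} holds because $\sum_i\delta_i<\infty$. Moreover $M_0=D^2\hPhi_0$ and, the sets $G_i$ being nested,
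\begin{equation}\label{Mrec}
M_{j+1}=D^2\hPhi_{j+1}\quad\text{a.e. in }G_j,\qquad M_{j+1}=M_j+\delta_j\Pi\quad\text{a.e. outside }G_j.
\end{equation}
By induction, $M_j\ge0$. Since $M_j=D^2\hPhi_j$ a.e.\ in $G_j$, the first part of \eqref{t:gain} follows from \eqref{attained}. Outside $G_j$ we have $\hPhi_j=\Phi_j$ and thus $\det D^2\hPhi_j\ge f$ a.e. This gives the second part of \eqref{t:gain} for $j=0$. It also gives $\det M_{j+1}\ge f$ a.e.\ in $G_j\setminus G_{j+1}$, while outside $G_j$ we have $\det M_{j+1}\ge\det M_j\ge f$ a.e., by \eqref{Mrec} and induction.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:est}: Absorbing the loss of convexity}\label{sec:est}

\begin{lemma}\label{lem:admissible}
In the setting of Theorem~\ref{thm:est} with $O=B_4$, the functions from Lemma~\ref{lem:test} satisfy
\[
\int_{B_3}A:D^2\varphi_j\le C_2\sqrt L\qquad\text{for all }j\ge0.
\]
\end{lemma}
\begin{proof}
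Let $\chi_\delta\ge0$, $\delta\in(0,1)$, be standard mollifiers on $\R^4$. The singular part of the distributional Hessian of $\varphi_j$ is positive semidefinite by (M1). Hence, with some $c_1>0$ depending on $j$,
\[
D^2(\chi_\delta*\varphi_j)\ge\chi_\delta*D^2\varphi_j\ge-c_1I,
\]
and the middle term converges to $D^2\varphi_j$ a.e. As $0\le A\in L^1(B_4)$, Fatou's lemma, \eqref{divdiv} and \eqref{t:L2} yield
\[
\int_{B_3}A:D^2\varphi_j\le\liminf_{\delta\to0}\int_{B_4}A:D^2(\chi_\delta*\varphi_j)=\int_{B_4}S:D_x^2\varphi_j\le C_2\sqrt L.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dual}
In the setting of Theorem~\ref{thm:est} with $O=B_4$, there is $C_3=C_3(\gamma,a,L)>0$ such that
\[
\int_{B_1}(f\rho p^3)^{\frac14}\le C_3\qquad\text{for every $f$ as in \eqref{f}.}
\]
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:test} with $\alpha:=\frac15(1-\frac1\gamma)$ and put $y_j:=\int_{B_3}A:M_j\ge0$. From \eqref{t:M}, \eqref{def:A}, Lemma~\ref{lem:admissible} and $\int_{B_3}\tr A\le3L$ we get
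\begin{equation}\label{yj}
y_j\le c_1+\sum_{i<j}2^{(1+4\alpha)i}\int_{G_i}\rho,\qquad\text{where }c_1:=C_2(\sqrt L+3L).
\end{equation}
In particular, $y_j$ is finite. On the other hand, $A\ge a\rho^\gamma\Pi$ and $M_i\ge0$, so the first part of \eqref{t:gain} shows that
\[
a\,2^i\int_{G_i}\rho^\gamma\le y_i.
\]
We combine this with H\"older's inequality and \eqref{t:G}. As $\frac1\gamma=1-5\alpha$, we obtain, with $c_2:=C_2^{5\alpha}a^{-1/\gamma}$,
\[
2^{(1+4\alpha)i}\int_{G_i}\rho\le2^{(1+4\alpha)i}|G_i|^{5\alpha}\Big(\frac{y_i}{a2^i}\Big)^{\frac1\gamma}\le c_2\,2^{(1+4\alpha-10\alpha-(1-5\alpha))i}\,y_i^{\frac1\gamma}=c_2\,2^{-\alpha i}\,y_i^{\frac1\gamma}.
\]
By \eqref{yj}, the number $Y_j:=\max_{i\le j}y_i$ therefore satisfies
\[
Y_j\le c_1+\frac{c_2}{1-2^{-\alpha}}Y_j^{\frac1\gamma}.
\]
Since $\gamma>1$, it follows that $y_j\le c_3$ for all $j$, with $c_3$ depending only on $\gamma$, $a$ and $L$.

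For positive semidefinite $4\times4$ matrices, the inequality of arithmetic and geometric means gives $A:M\ge4(\det A\det M)^{1/4}$. The second part of \eqref{t:gain} hence implies
\[
4\int_{B_1\setminus G_j}(f\rho p^3)^{\frac14}\le y_j\le c_3.
\]
The sets $G_j$ decrease to a null set, and the claim follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:est}]
We cover $K$ by finitely many balls whose fourfold enlargements lie in $O$. Composing $\rho$, $u$, $p$ and $S$ with a map $z\mapsto z_0+Rz$ preserves \eqref{sys:rho}, \eqref{sys:m} and $p\ge a\rho^\gamma$, and replaces $L$ by $R^{-4}L$. It thus suffices to estimate the integral over $B_1$ when $O=B_4$. For $n\in\N$ let $g:=\min\{\rho^{1/3}p,n\}\one_{B_1}$. Unless $g=0$ a.e., we may use $f:=g/\int g$ in Lemma~\ref{lem:dual}. Because $\rho p^3\ge g^3$, this results in $(\int g)^{3/4}\le C_3$, and we let $n\to\infty$.
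\end{proof}

\subsection{Equiintegrability of the pressure and the convective term}

We return to the approximate solutions and set
\begin{equation}\label{exponents}
q:=\gamma+\frac13>\frac32,\qquad r:=\frac{2q}{q+1}>\frac65,\qquad\sigma:=\min\Big\{\frac{16}{15},\frac{6r}{6+r}\Big\}>1.
\end{equation}
This is the only place where $\gamma>\frac76$ is used.

\begin{lemma}\label{lem:local}
For every $T>0$ and every compact $K\subset\Om_T$ there is $C_4=C_4(K,T)>0$ such that for all $\eps$,
\begin{align}
&\norm[L^q(K)]{\rhe}+\norm[L^\sigma(K)]{p_\eps(\rhe)}+\norm[L^\sigma(K)]{\me\otimes\ue}\le C_4,\label{loc1}\\
&\norm[L^3((0,T);\Lom r)]{\rhe\one_K}+\norm[L^3((0,T);\Lom r)]{\me\one_K}\le C_4.\label{loc2}
\end{align}
Moreover, $\eps\rhe^5\to0$ in $L^1(K)$ as $\eps\to0$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:energy} and Theorem~\ref{thm:est} provide $c_1>0$ with $\int_K\rhe^{1/3}p_\eps(\rhe)\le c_1$ for all $\eps$. This bounds $\rhe$ in $L^q(K)$. Since $p_\eps(s)\le(a+1)(1+s)^5$, it also bounds $p_\eps(\rhe)$ in $L^{16/15}(K)$. Furthermore,
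\[
\eps\int_K\rhe^5\le\eps n^5|K|+c_1n^{-\frac13}\qquad\text{for every }n\in\N,
\]
which proves the last assertion. As $\frac1r=\frac1{2q}+\frac12$, H\"older's inequality and Lemma~\ref{lem:energy} show that
\[
\norm[\Lom r]{\rhe\one_K}+\norm[\Lom r]{\me\one_K}\le2\sqrt{C_1}\,\norm[\Lom q]{\rhe\one_K}^{\frac12}\qquad\text{a.e. in }(0,T).
\]
The right-hand side is bounded in $L^{2q}((0,T))$, and $2q>3$, so \eqref{loc2} follows. Finally, $\ue$ is bounded in $L^2((0,T);\Lom6)$, whence $\me\otimes\ue\one_K$ is bounded in $L^{6/5}((0,T);\Lom{\frac{6r}{6+r}})$.
\end{proof}

\section{Weak limits. The effective viscous flux}\label{sec:limit}

The bounds in \eqref{loc2} are used through the following lemma on products.

\begin{lemma}\label{lem:product}
Let $T>0$ and $s>\frac65$. Let $(v_n)$ be bounded in $L^3((0,T);\Lom s)$ with $v_n(t)\wto v(t)$ in $\Lom1$ for a.e.\ $t$, and let $w_n\wto w$ in $L^2((0,T);W_0^{1,2}(\Om))$. Then $\iT v_nw_n\to\iT vw$.
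\end{lemma}
\begin{proof}
By Fatou's lemma, $v\in L^3((0,T);\Lom s)$. The embedding $\Lom1\hookrightarrow W^{-2,2}(\Om)$ is compact, so $\norm[W^{-2,2}(\Om)]{v_n(t)-v(t)}\to0$ for a.e.\ $t$. These norms are bounded in $L^3((0,T))$ and therefore tend to zero in $L^2((0,T))$. As $\Lom s\hookrightarrow W^{-1,2}(\Om)$ is compact as well, Ehrling's lemma gives for every $\delta>0$ some $c_\delta>0$ with
\[
\norm[W^{-1,2}(\Om)]{\cdot}\le\delta\norm[\Lom s]{\cdot}+c_\delta\norm[W^{-2,2}(\Om)]{\cdot}.
\]
Hence $v_n\to v$ in $L^2((0,T);W^{-1,2}(\Om))$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:conv}
There are a sequence $\eps=\eps_n\searrow0$ and functions $\rho$, $m$, $u$, $\pbar$, $\bk$, $\hk$, $d_k$, $\omega_k$ such that for all $T>0$, $k\in\N$ and $s\in(1,\infty)$,
\begin{align}
\rhe&\to\rho&&\text{in }C_w([0,T];\Lom\gamma),\label{c:rho}\\
\me&\to m&&\text{in }C_w([0,T];\Lom{\frac{2\gamma}{\gamma+1}}),\label{c:m}\\
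b_k(\rhe)&\to\bk&&\text{in }C_w([0,T];\Lom s),\label{c:b}\\
\ue&\wto u&&\text{in }L^2((0,T);W_0^{1,2}(\Om)),\label{c:u}\\
p_\eps(\rhe)&\wto\pbar&&\text{in }L^\sigma_{loc}(\Om_T),\label{c:p}\\
h_{k\eps}:=\big(\rhe b_k'(\rhe)-b_k(\rhe)\big)\dv\ue&\wto\hk&&\text{in }L^2(\Om_T),\label{c:h}\\
\big(b_k(\rhe)-\bk\big)\dv\ue&\wto d_k&&\text{in }L^2(\Om_T),\label{c:d}\\
|b_k(\rhe)-b_k(\rho)|^{\gamma+1}&\wto\omega_k&&\text{in }L^2(\Om_T).\label{c:omega}
\end{align}
Moreover, $\rho(0)=\rho_0$, $m(0)=m_0$, and
\begin{equation}\label{order}
\pbar\ge a\rho^\gamma,\qquad\bk\le b_k(\rho)\le\rho,\qquad\norm[L^1(\Om_T)]{\rho-\bk}\le C_1Tk^{1-\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi\in C_c^\infty(\Om)$. The functions $\io\rhe\psi$, $\io\me\psi$ and $\io b_k(\rhe)\psi$ are continuous on $[0,T]$ (for the last one, see Lemma~\ref{lem:Lk}). Their derivatives are bounded in $L^2((0,T))$ by the equations and Lemma~\ref{lem:energy}. The Arzel\`a--Ascoli theorem thus yields \eqref{c:rho}--\eqref{c:b}. The remaining limits exist by Lemmata~\ref{lem:energy} and~\ref{lem:local}, and a diagonal argument covers all $T$ and $k$. The initial values are identified by \eqref{approx:init} and dominated convergence.

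By the last assertion of Lemma~\ref{lem:local}, also $a\rhe^\gamma\wto\pbar$ in $L^1_{loc}(\Om_T)$. So \eqref{order} follows from the convexity of $s\mapsto s^\gamma$, the concavity of $b_k$, and \eqref{bk}.
\end{proof}

From now on, all limits in $\eps$ are taken along this sequence.

\begin{lemma}\label{lem:limiteq}
We have $m=\rho u$ a.e.\ and $\me\otimes\ue\wto m\otimes u$ in $L^\sigma_{loc}((0,\infty)\times\Om)$. Equation \eqref{sys:m} holds in $\cD'((0,\infty)\times\Om)$ with $\pbar$ in place of $p$. Equation \eqref{sys:rho} and
\begin{equation}\label{eq:bk}
(\bk)_t+\dv(\bk u)+\hk=0,\qquad k\in\N,
\end{equation}
hold in $\cD'((0,\infty)\times\R^3)$.
\end{lemma}
\begin{proof}
For $\zeta\in C_c^\infty(\Om_T)$, \eqref{loc2}, \eqref{c:rho} and \eqref{c:m} allow us to apply Lemma~\ref{lem:product} to the products of $\zeta\rhe$ and of $\zeta\me$ with $\ue$. Together with \eqref{loc1}, this proves the first sentence. For $\zeta\in C_c^\infty((0,T)\times\R^3)$, the same lemma applies to the product of $b_k(\rhe)$ with $\zeta\ue$. We can now pass to the limit in every term of \eqref{sys:rho}, \eqref{sys:m} and \eqref{renorm} with $\beta=b_k$.
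\end{proof}

The next lemma is Lions' identity for the effective viscous flux. We abbreviate $\nu:=\lambda+2\mu>0$.

\begin{lemma}\label{lem:flux}
For all $T>0$, $k\in\N$ and $\zeta\in C_c^\infty(\Om_T)$,
\[
\lim_{\eps\to0}\iT\zeta\,a\rhe^\gamma\,\big(b_k(\rhe)-\bk\big)=\nu\iT\zeta d_k.
\]
\end{lemma}
\begin{proof}
We use the operators $\cA:=\nabla\Delta^{-1}$ and $\cR_{ij}:=\partial_i\partial_j\Delta^{-1}$ on $\R^3$, applied to functions extended by zero, and sum over repeated indices. The $\cR_{ij}$ are symmetric and bounded on $L^s(\R^3)$ for $1<s<\infty$.

Let $w:=\cA\bk$. Then $w\in L^\infty((0,T);W^{1,s}(\Om))$ for all $s<\infty$ and $\dv w=\bk$. By \eqref{eq:bk},
\[
\partial_tw_i=-\cR_{ij}(\bk u_j)-\cA_i\hk\in L^2((0,T);\Lom6).
\]
Near the support of $\zeta$, the functions $m\otimes u$ and $\pbar$ belong to $L^\sigma$, and $m$ belongs to $L^2_tL_x^{6/5}$ by \eqref{loc2}. By mollification, $\zeta w$ is therefore an admissible test function in the limiting momentum equation. As $\nabla w$ is symmetric, integration by parts gives
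\[
\iT\zeta\,\partial_ju_i\,\partial_jw_i=\iT\zeta\,\bk\dv u+\iT w\cdot\big((\dv u)\nabla\zeta-\partial_i\zeta\,\nabla u_i\big).
\]
Testing by $\zeta w$ hence results in
\begin{equation}\label{fluxid}
\iT\zeta(\pbar-\nu\dv u)\,\bk=\iT u\cdot W+\iT\zeta m\cdot\cA\hk-\iT w\cdot F,
\end{equation}
where
\begin{align*}
W_j&:=\bk\,\cR_{ij}(\zeta m_i)-\zeta m_i\,\cR_{ij}\bk,\\
F&:=\zeta_tm+(m\otimes u+\pbar I-S)\nabla\zeta-\mu\big((\dv u)\nabla\zeta-\partial_i\zeta\,\nabla u_i\big).
\end{align*}
In the same way, \eqref{fluxid} holds with $\ue$, $\me$, $p_\eps(\rhe)$, $b_k(\rhe)$, $h_{k\eps}$ in place of $u$, $m$, $\pbar$, $\bk$, $\hk$, and with the corresponding functions $w_\eps$, $W_\eps$, $F_\eps$. We show that the three integrals on the right converge.

Since $\cA\colon\Lom4\to C(\overline\Om)$ is compact, \eqref{c:b} implies $w_\eps\to w$ uniformly in $\Om_T$. Also $F_\eps\wto F$ in $L^\sigma(\Om_T)$, which settles the third integral.

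By \eqref{c:h}, $\cA h_{k\eps}\wto\cA\hk$ in $L^2((0,T);W^{1,2}(\Om))$. After multiplying these functions by a cut-off in $C_c^\infty(\Om)$ which equals $1$ wherever $\zeta\ne0$, we can treat the second integral by Lemma~\ref{lem:product}.

For the first integral we use the following consequence of the div-curl lemma \cite[Lemma~3.4]{FNP}: If $v_n\wto v$ in $L^{s_1}(\R^3)$ and $g_n\wto g$ in $L^{s_2}(\R^3)$, where $s_1,s_2\in(1,\infty)$ and $\frac1s:=\frac1{s_1}+\frac1{s_2}<1$, then $v_n\cR_{ij}g_n-g_n\cR_{ij}v_n\wto v\cR_{ij}g-g\cR_{ij}v$ in $L^s(\R^3)$. By \eqref{c:m} and \eqref{c:b}, we thus have $W_\eps(t)\wto W(t)$ in $\Lom1$ for every $t$. By \eqref{loc2}, $W_\eps$ is bounded in $L^3((0,T);\Lom s)$ for each $s\in(\frac65,r)$. Lemma~\ref{lem:product} therefore applies once more.

We have shown that
\[
\lim_{\eps\to0}\iT\zeta\big(p_\eps(\rhe)-\nu\dv\ue\big)b_k(\rhe)=\iT\zeta(\pbar-\nu\dv u)\,\bk=\lim_{\eps\to0}\iT\zeta\big(p_\eps(\rhe)-\nu\dv\ue\big)\bk.
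\]
In view of \eqref{c:d} and $\eps\rhe^5\to0$ in $L^1_{loc}(\Om_T)$, this is the claim.
\end{proof}

\section{Proof of Thm.~\ref{thm:main}: Strong convergence of the density}\label{sec:proof}

It remains to show that $\pbar=a\rho^\gamma$. We begin with Feireisl's bound for the oscillations of the density.

\begin{lemma}\label{lem:osc}
For every $k\in\N$ we have $a\omega_k\le\nu d_k$ a.e. For every $T>0$ there is $C_5=C_5(T)>0$ such that
\[
\norm[L^{\gamma+1}(\Om_T)]{b_k(\rho)-\bk}+\limsup_{\eps\to0}\norm[L^{\gamma+1}(\Om_T)]{b_k(\rhe)-\bk}\le C_5\qquad\text{for all }k\in\N.
\]
\end{lemma}
\begin{proof}
Since $0\le b_k'\le1$, we have $|b_k(s)-b_k(\tau)|^{\gamma+1}\le(s^\gamma-\tau^\gamma)(b_k(s)-b_k(\tau))$ for $s,\tau\ge0$. For $0\le\zeta\in C_c^\infty(\Om_T)$, Lemma~\ref{lem:flux} hence gives
\begin{align*}
a\iT\zeta\omega_k&\le\lim_{\eps\to0}\iT\zeta\,(a\rhe^\gamma-a\rho^\gamma)\big(b_k(\rhe)-b_k(\rho)\big)\\
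&=\nu\iT\zeta d_k+\iT\zeta\,(\pbar-a\rho^\gamma)\big(\bk-b_k(\rho)\big).
\end{align*}
The last integral is nonpositive by \eqref{order}, which proves the first claim.

Let $X_k:=(\iT\omega_k)^{1/(\gamma+1)}<\infty$. By \eqref{c:omega} and weak lower semicontinuity, the two terms to be estimated are at most $X_k$ and $2X_k$, respectively. As $\gamma+1>2$, \eqref{c:d} and Lemma~\ref{lem:energy} then provide $c_1>0$, independent of $k$, such that
\[
aX_k^{\gamma+1}\le\nu\iT d_k\le c_1X_k.
\]
Thus $(X_k)$ is bounded.
\end{proof}

\begin{lemma}\label{lem:renorm}
The pair $(\rho,u)$ satisfies \eqref{renorm} in $\cD'((0,\infty)\times\R^3)$.
\end{lemma}
\begin{proof}
Let $T>0$ and $\beta\in C^1([0,\infty))$ with $\beta'=0$ on $[R,\infty)$. We apply Lemma~\ref{lem:DL} to \eqref{eq:bk}. By \eqref{order}, $\bk\to\rho$ in $L^1(\Om_T)$ as $k\to\infty$, and $\beta$ and $s\mapsto s\beta'(s)$ are bounded and continuous. It therefore suffices to show that $\beta'(\bk)\hk\to0$ in $L^1(\Om_T)$.

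Let $Z_k:=\{z\in\Om_T\mid\bk(z)\le R\}$ and $g_{k\eps}:=b_k(\rhe)\one_{\{\rhe\ge k\}}$. By \eqref{c:h}, \eqref{bk} and Lemma~\ref{lem:energy},
\[
\int_{Z_k}|\hk|\le\sqrt{3C_1}\,\limsup_{\eps\to0}\norm[L^2(Z_k)]{g_{k\eps}}.
\]
Here $\norm[L^1(Z_k)]{g_{k\eps}}\le C_1Tk^{1-\gamma}$, and Lemma~\ref{lem:osc} shows that
\[
\limsup_{\eps\to0}\norm[L^{\gamma+1}(Z_k)]{g_{k\eps}}\le C_5+R\,|\Om_T|^{\frac1{\gamma+1}}.
\]
Since $1<2<\gamma+1$, interpolation yields $\int_{Z_k}|\hk|\to0$ as $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:strong}
For every $T>0$ we have $\rhe\to\rho$ in $L^1(\Om_T)$. In particular, $\pbar=a\rho^\gamma$.
\end{lemma}
\begin{proof}
By Lemmata~\ref{lem:limiteq} and~\ref{lem:renorm}, the identity \eqref{Lk} holds for $(\rho,u)$ as well as for $(\rhe,\ue)$. We subtract the two identities. As $\rho_{0\eps}\to\rho_0$ in $\Lom1$, $\rhe(T)\wto\rho(T)$ in $\Lom1$ and $L_k$ is convex, we obtain
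\[
0\le\lim_{\eps\to0}\io\big(L_k(\rhe(T))-L_k(\rho(T))\big)=\iT\big(b_k(\rho)-\bk\big)\dv u-\iT d_k.
\]
By Lemma~\ref{lem:osc}, this implies
\[
a\iT\omega_k\le\nu\,\norm[L^2(\Om_T)]{b_k(\rho)-\bk}\norm[L^2(\Om_T)]{\dv u}.
\]
The right-hand side vanishes as $k\to\infty$, because $b_k(\rho)-\bk$ tends to zero in $L^1(\Om_T)$ by \eqref{order} and is bounded in $L^{\gamma+1}(\Om_T)$. From \eqref{bk} and \eqref{c:omega} we finally infer that
\[
\limsup_{\eps\to0}\norm[L^1(\Om_T)]{\rhe-\rho}\le2C_1Tk^{1-\gamma}+|\Om_T|^{\frac\gamma{\gamma+1}}\Big(\iT\omega_k\Big)^{\frac1{\gamma+1}}\to0\qquad\text{as }k\to\infty.
\]
Thus $a\rhe^\gamma\to a\rho^\gamma$ in measure, which identifies the weak limit $\pbar$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
The functions $\rho$ and $m$ from Lemma~\ref{lem:conv} are weakly continuous and attain the initial data, and $u\in L^2((0,\infty);W_0^{1,2}(\Om))$ by Lemma~\ref{lem:energy}. By Lemmata~\ref{lem:limiteq}, \ref{lem:renorm} and~\ref{lem:strong}, $m=\rho u$, and \eqref{sys:rho}, \eqref{sys:m} and \eqref{renorm} hold with $p=a\rho^\gamma$. The function $(s,\xi)\mapsto\frac{|\xi|^2}{2s}+\frac a{\gamma-1}s^\gamma$, with the values $0$ at $(0,0)$ and $\infty$ at $(0,\xi)$ for $\xi\ne0$, is convex and lower semicontinuous on $[0,\infty)\times\R^3$. So \eqref{energy} follows from the energy inequalities for $(\rhe,\ue)$ by \eqref{initenergy}, \eqref{c:rho}, \eqref{c:m} and \eqref{c:u}. The additional regularity of $\rho$ is contained in Lemma~\ref{lem:Lk} and \eqref{loc1}.
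\end{proof}

\end{document}
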